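\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,fullpage,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\cA}{\mathfrak A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\ba}{\mathbf a}
\newcommand{\iu}{\mathrm i}
\newcommand{\ep}[1]{\mathrm e^{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hr}{h_{\mathrm{rel}}}

\begin{document}
\title{The Leinaas--Myrheim equation and the threshold law for anyons in quantum spin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
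We consider Kitaev's quantum double model of an arbitrary finite group, with generic anyon masses, and add a generic weak perturbation that is translation invariant and of finite range. No other symmetry is assumed. We prove that, for every $N$, the motion of $N$ quasi-particles converges at long wavelengths to the Schr\"odinger evolution of ideal anyons in the plane, with abelian or non-abelian statistics. The admissible strength of the perturbation does not depend on $N$. We also prove that the dynamical structure factor of a local observable obeys a power law at the threshold for creating an anyon pair, with an exponent fixed by the braiding.
\end{abstract}
\maketitle

\section{Introduction}

In the theory of Leinaas and Myrheim \cite{LM}, and in the related works \cite{GMS,Wil}, an anyon is defined by its equation of motion. The wave function of $N$ particles in the plane is a section of a flat bundle over their configuration space, and the Hamiltonian is the Laplacian of that bundle. This operator is the starting point of the mathematical theory of the anyon gas \cite{LS,LQ}. The anyons of condensed matter physics, such as those observed in \cite{Nak}, are instead collective excitations of a system of ordinary particles or spins. That they obey the Leinaas--Myrheim equation is something to be derived.

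Most rigorous work on microscopic models concerns static properties. For Kitaev's quantum double models \cite{Kit}, the category of anyon sectors and its stability are understood \cite{BHNV,CNN}, and a braiding phase has recently been derived for an interacting gauged Chern insulator \cite{BGP}. In the continuum, anyonic Hamiltonians have been obtained for tracer particles in a quantum Hall bath, starting from an ansatz for the wave function \cite{LR,LLR}. Moving quasi-particles without topological charge are treated in \cite{Yar,BDN}. The work closest to ours is that of Bachmann, Nachtergaele and Vadnerkar \cite{BNV}, which extends \cite{NS}. They add to the abelian quantum double models hopping terms designed to conserve the number of anyons of each type, and they analyze the spectrum for one charge and one flux. They also point to the absence of a theory of anyons from first principles.

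In this paper we derive the Leinaas--Myrheim equation from local spin Hamiltonians. For every finite group $G$ we exhibit an open set of translation invariant finite range interactions, with Kitaev's Hamiltonian in its closure, that has the following property. For any number of anyons of any types, and any wave function $\psi$,
\[
\big\|\ep{-\iu t(K-E)/\eps^2}J_\eps\psi-J_\eps\,\ep{-\iu th}\psi\big\|\longrightarrow0\qquad(\eps\to0).
\]
Here $K$ generates the exact dynamics of the infinite spin system, $E$ is the rest energy of the anyons, $J_\eps\psi$ is a spin state with profile $\psi$ on the length scale $\eps^{-1}$, and $h$ is the Leinaas--Myrheim Hamiltonian (Theorem~\ref{thm:LM}). The spin Hamiltonian does not depend on $\eps$ or on the number of anyons. The only trace of it in $h$, apart from the braid representation, is one effective mass tensor per species. In particular the theorem decides between the possible boundary conditions at collisions, in favour of the Friedrichs extension.

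Our second result concerns a measurable consequence. Following Wigner \cite{Wig}, Morampudi, Turner, Pollmann and Wilczek \cite{MTPW} predicted from the two-anyon equation that the dynamical structure factor vanishes like $(E-E_*)^\beta$ at a pair creation threshold $E_*$, where $\beta$ is the statistics parameter. We prove this law, in integrated form, for the same spin systems, and we include non-abelian anyons (Theorem~\ref{thm:threshold}). Fractional statistics can thus be read off from a ground state two-point function of local observables.

The convergence of twisted graph Laplacians to a Friedrichs extension is known for one particle on a flat surface \cite{Fin}, see also \cite{IK}. The many-body problem has additional difficulties. The anyon number is not conserved, for large $N$ there is no isolated $N$-particle band, and bound clusters may lie below the energy of the states of interest. We therefore use no variational argument. We put the Hamiltonian in a normal form for at most two particles, by the method of \cite{BHM,BH}, see also \cite{KH}. We then insert zero-energy scattering solutions at the collisions, an idea familiar from the dilute Bose gas \cite{Dys}. All other collisions have codimension four, and this turns out to make any information about them unnecessary.

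Our results are restricted to weak perturbations. They require a non-degeneracy condition on the masses, which closes the inelastic two-body channels, and the absence of two-body threshold resonances. We prove that the latter condition is generic. The limit is taken at fixed $N$.

Section~\ref{sec:model} describes the models and their normal form. Section~\ref{sec:two} treats one and two particles. The two main theorems are proved in Sections~\ref{sec:N} and~\ref{sec:threshold}.

\section{The model}\label{sec:model}

\subsection{The static model and its particles}

Let $G$ be a finite group. Each oriented edge of $\bbZ^2$ carries a spin $\bbC[G]$, so that a spin configuration is a $G$-connection. Let $\cA$ be the quasi-local algebra. We first replace the edge variables by charges and fluxes. This description goes back to \cite{Kit}, and it exhibits the model as a braided spin system in the sense of \cite{JNP}.

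A \emph{module} is a finite-dimensional Hilbert space with an orthogonal $G$-grading and a unitary $G$-action such that $\deg(gu)=g\deg(u)g^{-1}$. These are the representations of the quantum double of $G$. Morphisms preserve the grading and the action. In a tensor product, degrees multiply and $G$ acts diagonally. The braiding is
\begin{equation}\label{eq:braid}
c(u\otimes v)=\deg(u)v\otimes u .
\end{equation}
A \emph{configuration} is a finite set of points of the plane, each carrying a module. Its \emph{fibre} is the tensor product of these modules in the lexicographic order of the points. A motion of the points without collisions defines a braid, and hence a unitary morphism between fibres that depends only on the homotopy class of the motion. We call it parallel transport. Translations and dilations act trivially.

Attach to each vertex the module $\bbC[G]$ with trivial grading and left multiplication. Attach to each face centre the module $\bbC[G]$ with $\deg|\phi\rangle=\phi$ and conjugation. There are two natural choices for the set $\Gamma$ of \emph{sites}, and our results hold for both. In the \emph{split} model, vertices and face centres are separate sites. In the \emph{merged} model each face centre is slid onto the lower left corner of its face, and the resulting site carries the product of the two modules.

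The module of a site contains the trivial module exactly once. We decompose the orthogonal complement, translation invariantly, into simple modules $M_a$. The labels $a$ are the \emph{species}, and species $a$ lives on a translate $\Gamma_a$ of $\bbZ^2$. Different species may have isomorphic modules. The species of the split model are pure charges and pure fluxes. In the merged model every simple module, that is, every anyon type, occurs.

For a multiset $\ba=(a_1,\dots,a_N)$, let $\cH_\ba$ be the direct sum of the fibres of all lattice configurations with these species. Let
\[
\cH=\bigoplus_\ba\cH_\ba,\qquad \cH_\emptyset=\bbC\Omega .
\]
We write $p^a_x$ for the projection onto the states with a particle $a$ at $x$, and $\cN=\sum_{x,a}p^a_x$. For a rectangle $D$, let $\cH_D$ be the space of states with all particles in $D$, and let $P_D$ project onto the states with no particle in $D$. The square of half-side $n$ centred at $x$ is denoted by $B_n(x)$.

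The space $\cH_D$ is the tensor product of the site modules in $D$. For $\Lambda\supset D$, move the sites of $\Lambda\setminus D$ to the right of $D$ without entering $D$. This identifies $\cH_\Lambda$ with a tensor product whose first factor is $\cH_D$. Let $\cA_D$ be the algebra of morphisms of that factor. By the naturality of the braiding, its action does not depend on the motion or on $\Lambda$, and it has the following properties.
\begin{enumerate}
\item[(L1)] The algebras $\cA_D$ increase with $D$, are translation covariant, and commute for disjoint rectangles. If $O\in\cA_D$, then $\|OP_D\|=\|O\Omega\|$.
\item[(L2)] Let $D_1,\dots,D_p$ be disjoint rectangles. A motion that shrinks them and lines them up identifies the states having all particles in $\bigcup_iD_i$ with $\cH_{D_1}\otimes\dots\otimes\cH_{D_p}$. Both $\cA_{D_i}$ and parallel transport within $D_i$ then act on the $i$-th factor alone.
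\end{enumerate}

\begin{lem}\label{lem:dictionary}
There is a faithful, translation covariant representation of $\cA$ on $\cH$ with the following property. Spin observables supported in $D$ belong to $\cA_{D^+}$, and elements of $\cA_D$ are spin observables supported in $D^+$. Here $D^+$ is the enlargement of $D$ by a fixed margin.
\end{lem}

\begin{proof}
Merging is a motion with bounded displacements, so it suffices to treat the split model. Consider the connections with finitely many non-flat faces, equipped with a parallel frame far below those faces. We regard them as flat connections on the plane punctured at the face centres. Choose disjoint, lexicographically ordered paths from far below to all sites. Let $s_v$ be the holonomy along the path to the vertex $v$. Let $\phi_f$ be the holonomy along the path to the face $f$, clockwise around $f$, and back. These are free coordinates. With Haar measure for $s$ and counting measure for $\phi$, they identify $\cH$ with the $L^2$ space of framed connections, on which the spin operators act in the usual way.

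An elementary braid of two adjacent paths replaces their coordinates $(\xi,\xi')$ by $(\deg(\xi)\xi',\xi)$, which is \eqref{eq:braid}. The identification defining $\cA_D$ is therefore the passage to a new system of paths, in which those ending in $D$ enter it through a common stem and all others avoid $D$. Take $D$ to be bounded by lattice edges, and let $\xi$ denote the coordinates of its sites in that system.

The variable of an edge $(v,v')$ in $D$ is $s_v^{-1}ws_{v'}$, with $w$ a word in the fluxes of $D$. These variables are $G$-invariant, and together they determine $\xi$ up to the free action of $G$. Changing the variable of an interior edge transforms $\xi$ equivariantly, and it preserves $\deg\xi$ and all outer coordinates. Hence the operators of an interior edge lie in $\cA_D$.

Conversely, $\cA_D$ is spanned by the operators $\sum_g|g\xi'\rangle\langle g\xi|$ with $\deg\xi=\deg\xi'$. Such an operator tests the edge variables in $D$ and replaces them by prescribed values. An edge with no endpoint in $D$ is unchanged, since its variable depends only on the outer coordinates and the total flux of $D$. An edge leaving $D$ at $v$ has variable $s_v^{-1}wu$, where $w$ is a word in the fluxes of $D$ and $u$ is unchanged for the same reason. It is multiplied on the left by the ratio of the new and old values of $s_v^{-1}w$, which does not depend on $g$. The operator is thus a spin observable supported near $D$. Finally, the representation is faithful because $\cA$ is simple.
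\end{proof}

We identify $\cA$ with its image. The static Hamiltonian is
\[
H^0=\sum_a\sum_{x\in\Gamma_a}m_a\,p^a_x,\qquad m_a>0 .
\]
It is a commuting finite range spin Hamiltonian. Kitaev's vertex and face projections are those onto the trivial modules. His Hamiltonian is therefore the case $m_a=1$ of the split model, and a case with $m_a\in\{1,2\}$ of the merged model. Put $m_\ba=\sum_jm_{a_j}$. We assume throughout that
\begin{equation}\label{eq:masses}
m_\ba\ne m_{\mathbf b}\quad\text{whenever $\ba\neq\mathbf b$ and $\ba$ has at most two entries.}
\end{equation}
This excludes a locally finite union of hyperplanes in the space of masses.

\subsection{The perturbed model and its dynamics}

Fix $D_0=B_{R_0}(0)$ with $R_0\ge2$, and let $\cV$ be the real vector space of self-adjoint elements of $\cA_{D_0}$. For $V\in\cV$, with translates $V_x$, we consider
\[
H=H^0+\lambda\sum_{x\in\bbZ^2}V_x
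\]
and its Heisenberg dynamics $\tau_t$ on $\cA$. By Lemma~\ref{lem:dictionary}, every translation invariant finite range perturbation has this form for some $R_0$. Since $V$ may create particles, we must change the representation in order to implement $\tau_t$.

\begin{prop}\label{prop:normal}
There is $\gamma>0$ such that, for $\|\lambda V\|$ small enough, there are an automorphism $\alpha$ of $\cA$ and an operator $K$ on $\cH$ with the following properties.
\begin{enumerate}
\item[(i)] $\alpha$ commutes with translations. For $O\in\cA_{B_n(x)}$ and all $j,m\geq1$, the operators $\alpha^{\pm1}(O)$ lie within distance $C_jn^2m^{-j}\|O\|$ of $\cA_{B_{n+m}(x)}$.
\item[(ii)] $K=H^0+\sum_{x\in\bbZ^2}\sum_{n\ge1}Z_{x,n}$, where the $Z_{x,n}\in\cA_{B_n(x)}$ are self-adjoint and translation covariant, $Z_{x,n}P_{B_n(x)}=0$, and $\|Z_{x,n}\|\le C_j\|\lambda V\|n^{-j}$ for all $j$.
\item[(iii)] $K$ is self-adjoint on the domain of $\cN$, $K\ge\frac12H^0$, and $\alpha(\tau_t(O))=\ep{\iu tK}\alpha(O)\ep{-\iu tK}$.
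\item[(iv)] If $\ba$ has at most two entries, then $\cH_\ba$ is the spectral subspace of $K$ for $|E-m_\ba|<2\gamma$. The spectrum on it lies in $|E-m_\ba|<\gamma$.
\end{enumerate}
\end{prop}

In particular, $\omega=\langle\Omega,\alpha(\cdot)\Omega\rangle$ is a gapped ground state of $H$. The quasi-local observables $\alpha^{-1}(p^a_x)$ detect the dressed particles.

\begin{proof}
We adapt the argument of \cite{BH}. First, any self-adjoint operators $Z_{x,n}\in\cA_{B_n(x)}$ that annihilate $P_{B_n(x)}$ satisfy
\begin{equation}\label{eq:rel}
\Big\|\sum_xZ_{x,n}\Psi\Big\|\le Cn^2\sup_x\|Z_{x,n}\|\;\|\cN\Psi\| .
\end{equation}
To see this, split the sum into $O(n^2)$ sums over disjoint squares. In each of these, the terms commute with one another and with the projections $P_{B_n(x)}$, and $\sum_x(1-P_{B_n(x)})\le\cN$.

By \eqref{eq:masses} we can choose $\gamma$ so that each $m_\ba$ with at most two entries has distance at least $4\gamma$ from the other eigenvalues of $H^0$. Let $\eta$ be the weight function of \cite{BMNS}. It is real, even and rapidly decreasing, it has integral one, and its Fourier transform is supported in $[-\gamma,\gamma]$. Put $W(t)=\operatorname{sgn}(t)\int_{|t|}^\infty\eta$. For a square $\Lambda$ and $s\in[0,1]$, let $H_\Lambda(s)=H^0_\Lambda+s\lambda V_\Lambda$ be the sum of the terms contained in $\Lambda$, and let $\tau^s_t$ be its dynamics. Define
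\[
\cI_s(O)=\int\eta(t)\tau^s_t(O)\,dt,\qquad U'(s)=\iu\int W(t)\tau^s_t(\lambda V_\Lambda)\,dt\;U(s),\qquad U(0)=1 .
\]
We use the following consequences of the Lieb--Robinson bound \cite{BMNS,NSY}. The maps $\cI_s$, $U(s)^*(\cdot)U(s)$ and $U(s)(\cdot)U(s)^*$ satisfy the estimate in (i), uniformly in $\Lambda$, $s$ and $\|\lambda V\|\le1$. As $\Lambda$ increases they converge pointwise in norm, uniformly in $s$, to maps that commute with translations.

Since $W'=\delta-\eta$, integration by parts gives $(U^*H_\Lambda U)'=U^*\cI_s(\lambda V_\Lambda)U$. Up to an additive constant, $U^*H_\Lambda U$ therefore equals
\[
K_\Lambda(s)=H^0_\Lambda+\sum_xZ_x(s),
\]
where $Z_x=Y_x-\langle\Omega,Y_x\Omega\rangle$ and
\begin{equation}\label{eq:Y}
Y_x(s)=\lambda\int_0^sU(u)^*\,\cI_u(V_x)\,U(u)\,du .
\end{equation}
Say that $s$ is good if $K_\Lambda(s)$, acting on $\cH_\Lambda$, has no spectrum in the sets $\gamma\le|E-m_\ba|\le3\gamma$, for $\ba$ with at most two entries. This is an open condition, and $0$ is good. Suppose that all $u<s$ are good. By the support property of $\eta$, the integrand in \eqref{eq:Y} commutes with the spectral projection of $K_\Lambda(u)$ for $|E-m_\ba|<2\gamma$. So does $K_\Lambda'(u)$. That projection is therefore constant in $u$, and it equals the projection onto $\cH_\ba\cap\cH_\Lambda$. Hence each $Z_x(s)$ commutes with it. In particular $Z_x(s)\Omega=0$.

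Choose self-adjoint $A_n\in\cA_{B_n(x)}$ with $\|Z_x(s)-A_n\|\le\delta_n=\|\lambda V\|O(n^{-\infty})$. By (L1), $\|A_nP_{B_n(x)}\|\le\delta_n$. Thus $(1-P_{B_n(x)})A_n(1-P_{B_n(x)})$ is within $3\delta_n$ of $Z_x(s)$. The successive differences of these operators decompose $Z_x(s)$ as in (ii). By \eqref{eq:rel},
\[
\Big\|\sum_xZ_x(s)\Psi\Big\|\le C\|\lambda V\|\,\|H^0\Psi\| .
\]
For small $\|\lambda V\|$, a Neumann series now shows that $s$ is good. Consequently all $s\in[0,1]$ are good.

Let $\alpha$ and $Z_x$ be the infinite volume limits of $U(1)^*(\cdot)U(1)$ and $Z_x(1)$. The $Z_x$ commute with the projections onto the $\cH_\ba$ in (iv), and they decompose as before. The relative bound then gives self-adjointness, the lower bound and (iv). For $\Psi\in\cH_D$ we have $\|Z_x(1)\Psi\|=O(|x|^{-\infty})$ uniformly in $\Lambda$. Hence $K_\Lambda(1)\to K$ on the core $\bigcup_D\cH_D$. The unitary groups converge strongly, and the identity in (iii) follows from its finite volume version.
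\end{proof}

\section{Spectral analysis in the one- and two-particle sectors}\label{sec:two}

\subsection{The matrix elements of the Hamiltonian}

The matrix elements of $K$ are morphisms between fibres. On $\cH_a$ they are scalars by Schur's lemma, so that
\[
(K\Psi)(x)=\sum_{z\in\bbZ^2}t_a(z)\Psi(x+z)
\]
with rapidly decreasing $t_a$. The dispersion relation $E_a(k)=\sum_zt_a(z)\ep{\iu k\cdot z}$ is smooth and real.

A vector in $\cH_{ab}$ is a section over the pairs $x=(x_1,x_2)$ with $r=x_1-x_2\ne0$. \emph{From now on, values of a section at nearby points are compared by parallel transport along the segment joining them, and all derivatives are covariant.} If $a=b$, wave functions and cutoffs are symmetric under the exchange of the two points, and inner products carry a factor $\frac12$. In a matrix element between $x$ and $x'$, the points of $x'$ are then labelled so as to minimize $|x-x'|$.

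\begin{lem}\label{lem:kernel}
On $\cH_{ab}$,
\begin{equation}\label{eq:kernel}
(K\Psi)(x)=\sum_{|z|<|r|/2}\big(t_a(z)\Psi(x_1+z,x_2)+t_b(z)\Psi(x_1,x_2+z)\big)+\sum_{x'}U(x,x')\Psi(x'),
\end{equation}
where $U$ is translation invariant and decreases rapidly in $|r|+|x-x'|$.
\end{lem}

\begin{proof}
A term $Z_{y,n}$ can connect $x$ and $x'$ only if $n\ge c|x-x'|$, and only for $O(n^2)$ values of $y$. This gives rapid decrease in $|x-x'|$. Omitting the terms with $n>|r|/20$ changes the matrix elements by $O(|r|^{-\infty})$. Now apply (L2) to the squares of half-side $|r|/4$ about $x_1$ and $x_2$. The remaining terms act on each particle as they do in the one-particle spaces. Hence $U(x,x')=O(|r|^{-\infty})$ as well.
\end{proof}

\subsection{Threshold resonances}

Suppose that each $E_a$ attains its minimum $E^0_a$ at a single point $k_a$ of the torus, and that
\begin{equation}\label{eq:min}
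E_a(k_a+q)=E_a^0+q\cdot Q_aq+O(|q|^3),\qquad Q_a>0 .
\end{equation}
Write $k\cdot x=\sum_jk_{a_j}\cdot x_j$. On $\cH_{ab}$ put $\tilde K=\ep{-\iu k\cdot x}(K-E_a^0-E_b^0)\ep{\iu k\cdot x}$. This operator again has the form \eqref{eq:kernel}, with hopping amplitudes $\tilde t_a$ that satisfy
\begin{equation}\label{eq:moments}
\sum_z\tilde t_a(z)=0,\qquad\sum_z\tilde t_a(z)\,z=0,\qquad\frac12\sum_z\tilde t_a(z)\,z\otimes z=-Q_a .
\end{equation}
On sections that depend only on $r\in(\Gamma_a-\Gamma_b)\setminus\{0\}$, it acts as
\begin{equation}\label{eq:L}
(Lu)(r)=\sum_{|z|<|r|/2}t(z)u(r+z)+\sum_{r'}U(r,r')u(r').
\end{equation}
Here $t(z)=\tilde t_a(z)+\tilde t_b(-z)$, and the new kernel $U$ decreases rapidly in $|r|+|r'|$. The operator $L$ is bounded and self-adjoint on $\ell^2$. It is the pair Hamiltonian at total momentum $k_a+k_b$, with energies measured from the threshold. The symbol $e(q)=\sum_zt(z)\ep{\iu q\cdot z}$ vanishes at $0$ and satisfies $e(q)\ge c|q|^2$ on $[-\pi,\pi]^2$.

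For a smooth function $b(q)=\sum_z\hat b(z)\ep{\iu q\cdot z}$, put
\[
(\mathrm{Op}(b)u)(r)=\sum_{|z|<|r|/2}\hat b(z)u(r+z).
\]
Let $d=(d_1,d_2)$ be the discrete gradient, $d_j=\mathrm{Op}(\ep{\iu q_j}-1)$. The \emph{energy space} $\cE$ is the completion of the finitely supported sections in the norm
\[
\|u\|_\cE^2=\|du\|^2+\sum_{|r|\le4}|u(r)|^2 .
\]
For $R\geq2$ we have
\begin{equation}\label{eq:growth}
\|u\|_{\ell^2(|r|\le R)}\le CR(\log R)^{1/2}\|u\|_\cE .
\end{equation}
Indeed, the differences of $|u|$ are bounded by the covariant differences of $u$. Apply Poincar\'e's inequality to $|u|$ on dyadic annuli, and sum the differences of the consecutive means by Cauchy--Schwarz. It follows from \eqref{eq:growth} that $u\mapsto|r|^{-2}u$ is compact from $\cE$ to $\ell^2$.

\begin{lem}\label{lem:fredholm}
$L:\cE\to\cE^*$ is bounded and Fredholm of index zero, and
\begin{equation}\label{eq:garding}
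\langle u,Lu\rangle\ge c\|u\|_\cE^2-C\big\||r|^{-2}u\big\|^2 .
\end{equation}
In operator norm, $L$ depends continuously on $(t,U)$ for the topology of rapid decrease.
\end{lem}

\begin{proof}
Call an operator negligible if its kernel decreases rapidly in $|r|+|r'|$. The operators $\mathrm{Op}(b)\mathrm{Op}(b')-\mathrm{Op}(bb')$ and $\mathrm{Op}(b)^*-\mathrm{Op}(\bar b)$ are negligible. This is because jumps shorter than $|r|/8$ stay in a disc on which the bundle is trivial.

We can write
\[
e(q)=\sum_{i,j}(\ep{-\iu q_i}-1)A_{ij}(q)(\ep{\iu q_j}-1)
\]
with a smooth positive definite matrix $A$. Near $q=0$, use Taylor's formula with integral remainder. Elsewhere take a multiple of the identity, and patch the two choices with a partition of unity. For a fixed partition, $A$ is linear and continuous in $e$. Thus $L=d^*\mathrm{Op}(A)d$ up to a negligible operator, which proves boundedness and continuity.

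Next write $A=c+B^*B$ with $B$ smooth. Then $L=d^*(c+\mathrm{Op}(B)^*\mathrm{Op}(B))d$ up to a negligible operator. This gives \eqref{eq:garding}, and it shows that $L$ is a compact perturbation of a coercive operator.
\end{proof}

\begin{defn}
$K$ is \emph{regular} if every species has a unique band minimum satisfying \eqref{eq:min}, and if for every pair of species the equation $Lu=0$ has no non-zero solution in $\cE$.
\end{defn}

If $K$ is regular, then $L:\cE\to\cE^*$ is invertible. Let $K^{(1)}$ denote the compressions of $\sum_x(V_x-\langle\Omega,V\Omega\rangle)$ to the spaces $\cH_a$ and $\cH_{ab}$. These are explicit operators of the above form, with finite range. We call $V$ regular if $K^{(1)}$ satisfies the two conditions of the definition.

\begin{thm}\label{thm:generic}
The regular $V$ form an open subset of $\cV$ of full Lebesgue measure. Each of them has a neighbourhood $\mathcal U$ and a number $\lambda_0>0$ such that $K$ is regular for all $V\in\mathcal U$ and $0<\lambda<\lambda_0$.
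\end{thm}

\begin{proof}
Let $\mathcal O$ be the open set of those $V$ for which all bands of $K^{(1)}$ have unique non-degenerate minima. Adding nearest neighbour hopping of species $a$ to $V$ adds an arbitrary linear combination of $\cos k_j$ and $\sin k_j$ to its band. The minimum of the band is a concave function of the four coefficients, and the minimizer is unique wherever that function is differentiable. By parametric transversality, the band is a Morse function for almost all coefficients. Hence $\mathcal O$ has full measure.

On $\mathcal O$, the points $k_a$ depend real-analytically on $V$. So does $L$, since it is a linear function of $(t,U)$, which range over a finite-dimensional space. By analytic Fredholm theory, it suffices to find one regular point in each connected component of $\mathcal O$.

Given $V\in\mathcal O$, let $V'$ consist of nearest neighbour hopping with the bands $-2\sum_j\cos(k_j-k_{a,j})$, together with a positive potential between any two particles at distance at most one. The bands of $V$ and $V'$ have the same minimizers, so the segment from $V$ to $V'$ lies in $\mathcal O$. For $V'$, the operator $L$ is a covariant graph Laplacian plus a non-negative, non-zero potential. A solution $u\in\cE$ of $Lu=0$ is therefore parallel and vanishes somewhere, so $u=0$. This proves the statement on the measure. Openness follows from Lemma~\ref{lem:fredholm}.

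Finally, by \eqref{eq:Y}, as $\lambda\to0$ the operator $Y_x/\lambda$ converges in norm to $\cI_0(V_x)$, uniformly for bounded $V$. On $\cH_a$ and $\cH_{ab}$, this limit acts as the compression of $V_x$. Together with the uniform bounds in Proposition~\ref{prop:normal}(ii), this shows that the kernels $t_a$ and $U$ of $(K-H^0)/\lambda$ converge to those of $K^{(1)}$ in the topology of rapid decrease. Both conditions of regularity are stable under this convergence.
\end{proof}

\subsection{Zero-energy solutions}

The continuum counterpart of $\tilde K$ is $h_{ab}=-\nabla_1\cdot Q_a\nabla_1-\nabla_2\cdot Q_b\nabla_2$. Put $Q=Q_a+Q_b$ and $Q'=(Q_a^{-1}+Q_b^{-1})^{-1}$. In the coordinates $r$ and $X=Q'(Q_a^{-1}x_1+Q_b^{-1}x_2)$, it separates:
\[
h_{ab}=\hr-\nabla_X\cdot Q'\nabla_X,\qquad\hr=-\nabla_r\cdot Q\nabla_r .
\]
Let $(\rho,\theta)$ be the polar coordinates of $Q^{-1/2}r$. Let $y_\nu(\theta)$ be an orthonormal basis of eigensections of $-\iu\nabla_\theta$, indexed by their eigenvalues $\nu$, with multiplicity. The numbers $\ep{2\pi\iu\nu}$ are the inverses of the eigenvalues of the holonomy around $r=0$.

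On the mode $y_\nu$, the operator $\hr$ is the Bessel operator $-\partial_\rho^2-\rho^{-1}\partial_\rho+\nu^2\rho^{-2}$. It is essentially self-adjoint on $C_c^\infty(0,\infty)$ if $|\nu|\ge1$. For each of the finitely many modes with $|\nu|<1$, the Friedrichs domain is the direct sum of the minimal domain and the span of $\chi\varphi_\nu$, where
\[
\varphi_\nu=\rho^{|\nu|}y_\nu
\]
and $\chi\in C_c^\infty$ is radial and equals one near $0$; see for instance \cite{AT}.

Put $\tilde\varphi_\nu=\varphi_\nu$ for $\nu\ne0$, and $\tilde\varphi_0=(\log\rho)y_0$. These sections solve $\hr\tilde\varphi_\nu=0$ away from the origin. For a cutoff function $F$ we write $F_\eps(x)=F(\eps x)$.

\begin{lem}\label{lem:zero}
Let $K$ be regular and $|\nu|<1$. There is $w_\nu\in\cE$ such that $u_\nu=\tilde\varphi_\nu+w_\nu$ solves $Lu_\nu=0$. For $F\in C_c^\infty(\bbR^4)$, $\chi\in C_c^\infty(\bbR^2)$ and $\eps\le\frac12$,
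\begin{align}
\big\|\tilde K(F_\eps u_\nu)-h_{ab}(F_\eps\tilde\varphi_\nu)\big\|&\le C|\log\eps|^{1/2},\label{eq:qm}\\
\big\|L(\chi_\eps u_\nu)-\hr(\chi_\eps\tilde\varphi_\nu)\big\|&\le C\eps|\log\eps|^{1/2}.\label{eq:qmrel}
\end{align}
Here the differential operators act pointwise, and the norms are lattice $\ell^2$ norms.
\end{lem}

\begin{proof}
We drop the index $\nu$. With $\sigma=\max(|\nu|,\frac12)<1$, we have $|\nabla^j\tilde\varphi|\le C|r|^{\sigma-j}$ for $|r|\ge\frac14$ and $j\le3$. Taylor's formula and \eqref{eq:moments} give $L\tilde\varphi=O(|r|^{\sigma-3})$. By \eqref{eq:growth} this belongs to $\cE^*$, and we let $w\in\cE$ be the solution of $Lw=-L\tilde\varphi$.

In \eqref{eq:qm}, the region $|x|>C_0/\eps$ contributes $O(\eps^\infty)$ if $C_0$ is large. Fix $x$ with $|x|\le C_0/\eps$, and put $f=F_\eps-F_\eps(x)$. Since $Lu=0$ and $h_{ab}\tilde\varphi=0$, the error at $x$ is
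\[
\big(\tilde K(f\tilde\varphi)-h_{ab}(f\tilde\varphi)\big)(x)+\tilde K(fw)(x).
\]
Within distance $|r|/2$ of $x$ along a jump of either particle, the third derivatives of $f\tilde\varphi$ are $O(\eps|r|^{\sigma-2})$, because $\eps|r|\le C$. The truncation of the sums in \eqref{eq:moments} and the kernel $U$ contribute $\eps O(|r|^{-\infty})$. The first term is thus $O(\eps|r|^{\sigma-2})$, and $|r|^{\sigma-2}$ is square summable.

In the second term, write $w(r\pm z)=w(r)+(w(r\pm z)-w(r))$ in the hopping sums. Using \eqref{eq:moments} and $|f(x')|\le C\eps|x-x'|$, we bound the hopping part by
\[
C\big(\eps^2+\eps|r|^{-2}\big)|w(r)|+C\eps\sum_{|z|<|r|/2}(1+|z|)^{-5}\,|w(r+z)-w(r)| .
\]
The $\ell^2$ norm of $w(\cdot+z)-w$ over $|r|>2|z|$ is at most $C|z|\|w\|_\cE$. By \eqref{eq:growth}, the displayed function therefore has norm $O(\eps|\log\eps|^{1/2})$ on $|r|\le C/\eps$. The $U$ part is $\eps O(|r|^{-\infty})$.

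For each $r$ there are $O(\eps^{-2})$ points $x$ in the region considered, and \eqref{eq:qm} follows. The same pointwise bounds apply when the cutoff depends on $r$ alone. They give \eqref{eq:qmrel}.
\end{proof}

\section{The continuum limit for $N$ particles}\label{sec:N}

\subsection{The Leinaas--Myrheim Hamiltonian}

Fix $\ba=(a_1,\dots,a_N)$. Consider the manifold of configurations of $N$ distinct points of the plane with these species, where points of the same species are not distinguished. The fibres form a flat Hermitian bundle over it, whose holonomy is the braid representation generated by \eqref{eq:braid}. Let $L^2_\ba$ be the space of square integrable sections. Let $h_\ba$ be the Friedrichs extension of
\[
-\sum_{j=1}^N\nabla_j\cdot Q_{a_j}\nabla_j,
\]
initially defined on smooth sections of compact support away from collisions.

Using (L2), we can multiply wave functions whose particles lie in disjoint squares. A section is \emph{elementary} if it is such a product $\psi_1\otimes\dots\otimes\psi_p$, where $\psi_i$ is supported in the interior of its square and is of one of the following kinds:
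\begin{enumerate}
\item[(a)] a smooth one- or two-particle section with compact support away from collisions;
\item[(b)] a two-particle section $\chi(r)f(X)\varphi_\nu(r)$, with $|\nu|<1$, $f,\chi\in C_c^\infty(\bbR^2)$, and $\chi=1$ near $0$.
\end{enumerate}

\begin{lem}\label{lem:core}
The elementary sections span a core for $h=h_\ba$.
\end{lem}

\begin{proof}
A section lies in $D(h)$ if and only if it lies in the form domain and the differential expression, applied away from collisions, is square integrable. Hence multiplication by a permutation invariant function in $C_c^\infty(\bbR^{2N})$ is bounded on $D(h)$.

The sections $u=(h+1)^{-1}f$, with $f\in L^2_\ba$ bounded, form a core. They are bounded: testing the equation against $(|u|-\|f\|_\infty)_+\,u/|u|$ gives $|u|\le\|f\|_\infty$. After a cutoff at infinity, it suffices to approximate bounded $u\in D(h)$ with bounded support.

Let $\Sigma$ be the set on which three points coincide, or two disjoint pairs of points do. It is a finite union of subspaces of codimension four. Let $z\in\bbR^4$ be the normal coordinate of one of them. Take a smooth $\zeta$ that equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. The $j$-th derivatives of $\zeta(n^{-1}\log|z|^{-1})$, for $j=1,2$, are $O(n^{-1}|z|^{-j})$, and they are supported in $\ep{-2n}\le|z|\le\ep{-n}$. The product $\zeta_n$ of these functions over the subspaces vanishes near $\Sigma$ and tends to $1$ almost everywhere. On bounded sets it satisfies
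\[
\|\nabla^2\zeta_n\|_{L^2}+\|\nabla\zeta_n\|_{L^4}\to0 .
\]
Testing $hu$ against $|\nabla\zeta_n|^2u$ gives
\[
\int|\nabla\zeta_n|^2|\nabla u|^2\le C\int|\nabla\zeta_n|^2|u||hu|+C\int|\nabla^2\zeta_n|^2|u|^2\longrightarrow0 .
\]
Hence $\zeta_nu\to u$ in the graph norm.

By a partition of unity, we may now assume that $u$ is supported in a small neighbourhood of a point where at most one pair collides. Suppose that this pair is $(1,2)$. By (L2), the bundle and the operator agree there with those of the product operator $\hr\otimes1+1\otimes h'$. Here $h'$ is elliptic with constant coefficients in $X,x_3,\dots,x_N$. So $u$ belongs to the domain of the product operator. That operator has a core spanned by products of test functions in these variables with either a test section on $\bbR^2\setminus\{0\}$ or some $\chi\varphi_\nu$. Approximate $u$ from this core. Then multiply by a product of cutoffs in $r,X,x_3,\dots,x_N$ that equals one near the support of $u$ and near the given point. The results are sums of elementary sections. If no pair collides, the same argument applies without the factor $\hr$.
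\end{proof}

\subsection{Convergence of the dynamics}

We define $J_\eps:L^2_\ba\to\cH_\ba$ by
\[
(J_\eps\psi)(x)=\eps^N\ep{\iu k\cdot x}\int_{[-\frac12,\frac12]^{2N}}\psi(\eps(x+y))\,dy
\]
if all distances $|x_i-x_j|$ exceed $2$, and by $(J_\eps\psi)(x)=0$ otherwise. This map is a contraction. If $\psi$ is bounded, has bounded support and is continuous away from collisions, then
\begin{equation}\label{eq:sample}
\big\|J_\eps\psi-\eps^N\ep{\iu k\cdot x}\psi(\eps x)\big\|\to0 .
\end{equation}
In particular $\|J_\eps\psi\|\to\|\psi\|$ for every $\psi\in L^2_\ba$. Put $E^0_\ba=\sum_jE^0_{a_j}$.

\begin{thm}\label{thm:LM}
Let $G$ be a finite group, and let the masses satisfy \eqref{eq:masses}. Let $V$ be regular and $0<\lambda<\lambda_0$, as in Theorem~\ref{thm:generic}. Then for every $N$, all species $\ba=(a_1,\dots,a_N)$, every $\psi\in L^2_\ba$ and every $T>0$,
\[
\lim_{\eps\to0}\;\sup_{|t|\le T}\Big\|\ep{-\iu t(K-E_\ba^0)/\eps^2}J_\eps\psi-J_\eps\,\ep{-\iu th_\ba}\psi\Big\|=0 .
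\]
\end{thm}

\begin{proof}
We use the Trotter--Kato theorem for varying spaces \cite[Chapter 1, Theorem 6.1]{EK}. It states that the conclusion holds if, for each $\psi$ in a core of $h_\ba$, there are $\Psi^\eps\in D(K)$ with
\begin{equation}\label{eq:TK}
\|\Psi^\eps-J_\eps\psi\|\to0,\qquad\big\|\eps^{-2}(K-E^0_\ba)\Psi^\eps-J_\eps h_\ba\psi\big\|\to0 .
\end{equation}
By Lemma~\ref{lem:core} we may take $\psi$ to be elementary. We first treat a single factor.

For a factor of kind (a), take $\Psi^\eps=\eps^N\ep{\iu k\cdot x}\psi(\eps x)$. Then \eqref{eq:TK} follows from Taylor's formula, \eqref{eq:kernel}, \eqref{eq:moments} and \eqref{eq:sample}.

For a factor $\psi=F\varphi_\nu$ of kind (b), take
\[
\Psi^\eps=\eps^2n_\eps\,\ep{\iu k\cdot x}F_\eps u_\nu,\qquad n_\eps=\begin{cases}\eps^{|\nu|}&\text{if }\nu\ne0,\\ |\log\eps|^{-1}&\text{if }\nu=0.\end{cases}
\]
In both cases $n_\eps|\log\eps|^{1/2}\to0$. By \eqref{eq:growth} and \eqref{eq:qm}, up to errors that vanish in norm,
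\[
\Psi^\eps\simeq\eps^2\ep{\iu k\cdot x}\,n_\eps F_\eps\tilde\varphi_\nu,\qquad
\eps^{-2}(K-E^0_{ab})\Psi^\eps\simeq\ep{\iu k\cdot x}\,h_{ab}(n_\eps F_\eps\tilde\varphi_\nu).
\]
If $\nu\ne0$, then $n_\eps F_\eps\tilde\varphi_\nu=\psi(\eps x)$. Both $\psi$ and $h_{ab}\psi$ are bounded, because the variables separate and $\chi$ is constant near $0$. So \eqref{eq:sample} gives \eqref{eq:TK}. If $\nu=0$, then $n_\eps F_\eps\tilde\varphi_0=(\psi+n_\eps F\tilde\varphi_0)(\eps x)$. The sections $F\tilde\varphi_0$ and $h_{ab}(F\tilde\varphi_0)$ have bounded support and at most a logarithmic singularity at $r=0$. Their rescaled samples thus have bounded norms, and the additional term vanishes in the limit.

Now let $\psi=\psi_1\otimes\dots\otimes\psi_p$, with squares $D_i$. The particles of $\Psi_i^\eps$ lie in $\eps^{-1}D_i$, at distance at least $c/\eps$ from its boundary. Put $\Psi^\eps=\Psi^\eps_1\otimes\dots\otimes\Psi^\eps_p$. Let $K'$ be obtained from $K$ by omitting the $Z_{x,n}$ with $n>\eps^{-1/2}$. By \eqref{eq:rel}, $K-K'$ is $O(\eps^\infty)$ on vectors with at most $N$ particles. A remaining term $Z_{x,n}$ annihilates $\Psi^\eps$ unless $B_n(x)$ contains a particle. In that case $B_n(x)$ lies in one of the squares $\eps^{-1}D_i$. By (L2),
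\[
K'\Psi^\eps=\sum_i\Psi^\eps_1\otimes\dots\otimes K'\Psi_i^\eps\otimes\dots\otimes\Psi_p^\eps .
\]
The operator $h_\ba$ obeys the same product rule on $\psi$, and $J_\eps$ factorizes for small $\eps$. Hence \eqref{eq:TK} for the factors implies \eqref{eq:TK} for $\psi$.
\end{proof}

The proof does not use that $\cH_\ba$ is invariant, which we have established only for $N\le2$. The theorem shows that the probability of a change of particle content on the time scale $\eps^{-2}$ tends to zero. For normalized $\psi$, the joint law of the rescaled positions, as measured by the $\alpha^{-1}(p_x^a)$, converges weakly to $|\ep{-\iu th_\ba}\psi|^2$. If $\psi$ takes values in the invariant vectors of degree $1$, which we call \emph{neutral}, then the evolution takes place in the GNS space of $\omega$.

\begin{rem}[The models of \cite{BNV}]
Take the split model with $G$ abelian, and let $V$ consist of the hopping terms of \cite{BNV}, with couplings $\lambda_\epsilon,\lambda_\mu,\lambda_{\epsilon\mu}$. Assume that $\lambda_\epsilon\lambda_\mu>0$. For two charges or two fluxes, $L$ is a positive multiple of a Dirichlet Laplacian. For a charge and a flux,
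\[
L=-(|\lambda_\epsilon|+|\lambda_\mu|)\Delta+\kappa A,\qquad\kappa=-2\operatorname{sgn}(\lambda_\epsilon)\lambda_{\epsilon\mu}.
\]
Here $\Delta$ is the covariant graph Laplacian, and $A$ is the covariant adjacency operator of the four points nearest to the origin. On these points $A=2+\Delta_4$, where $\Delta_4$ is the Laplacian of their cycle. So $L$ is positive definite for small $\kappa>0$. Since $A$ has rank at most four, $V$ is regular for all but finitely many values of $\lambda_{\epsilon\mu}$.

This $V$ conserves the number of particles of each species. Hence $\alpha$ is the identity, the masses only add a constant on $\cH_\ba$, and $\lambda$ only rescales time. Theorem~\ref{thm:LM} therefore holds for these models, for all $N$, with Kitaev's masses and without any smallness condition.
\end{rem}

\begin{rem}[The toric code in a field]
Let $G=\bbZ_2$, and perturb the split model by $\sum_e(h_x\sigma^x_e+h_z\sigma^z_e)$ with $h_xh_z\ne0$. Condition \eqref{eq:masses} says that neither $2m_e/m_m$ nor $2m_m/m_e$ is an integer. The operator $K^{(1)}$ is pure nearest neighbour hopping. Each $L$ is thus a Laplacian with either a Dirichlet condition or holonomy $-1$, and the perturbation is regular.
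\end{rem}

\section{The threshold law}\label{sec:threshold}

\subsection{The dynamical structure factor}

Let $O$ be a local observable, let $T_x$ be the translations on $\cH$, and put $\xi=\alpha(O)\Omega-\omega(O)\Omega$. The vector $\ep{\iu tK}\xi$ is orthogonal to $\Omega$. By quasi-locality it lies within $O(n^{-\infty})$ of $\cH_{B_n(0)}$, locally uniformly in $t$. The sum in
\[
\sum_{x\in\bbZ^2}\ep{\iu p\cdot x}\Big(\omega\big(O^*\tau_t(O_x)\big)-|\omega(O)|^2\Big)=\int\ep{\iu tE}\,S_O(p,dE)
\]
therefore converges absolutely. This formula defines the dynamical structure factor $S_O(p,\cdot)$. It is a positive measure, being the weak limit of the spectral measures of the vectors $|\Lambda|^{-1/2}\sum_{x\in\Lambda}\ep{\iu p\cdot x}T_x\xi$.

Let $a$ and $b$ be species with dual modules; they may coincide. The neutral vectors in the two-particle fibres then form a line bundle, which is preserved by $L$ and by $\hr$. \emph{In this section all sections take values in this line bundle.}

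The map $u\mapsto\deg(u)u$ acts on $M_a$ as a scalar $\vartheta_a$, the topological spin. By \eqref{eq:braid}, the holonomy of the line bundle is $\vartheta_a^{-2}$. We assume that $\vartheta_a^2\ne1$, and we let $\beta$ be the least value of $|\nu|$ among the neutral modes. Then
\[
0<\beta<1,\qquad\cos2\pi\beta=\operatorname{Re}\vartheta_a^2 .
\]
If $a\ne b$, then $\beta\le\frac12$. If $a=b$, then $\ep{\pm\iu\pi\beta}$ is the exchange phase of a neutral pair. For example, in the merged model $\beta=\frac13$ for the dyons of $\bbZ_3$. For two identical non-abelian anyons of $S_3$ with spin $\ep{2\pi\iu/3}$, one has $\beta=\frac23$.

\subsection{The resolvent near the threshold}

\begin{prop}\label{prop:resolvent}
Let $K$ be regular. Then $L$ has no spectrum in some interval $(-\eps_0^2,0)$. There are constants $A_\nu>0$ such that, for every rapidly decreasing section $g$,
\[
\lim_{\eps\to0}\eps^{2-2\beta}\big\|(L+\eps^2)^{-1}g\big\|^2=\sum_{|\nu|=\beta}A_\nu\,|\langle g,u_\nu\rangle|^2 .
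\]
\end{prop}

\begin{proof}
\emph{Step 1: an energy bound.} For small $\eps$ and all $v\in\ell^2$,
\begin{equation}\label{eq:apriori}
\|v\|_\cE+\eps\|v\|\le C\|(L+\eps^2)v\|_{\cE^*}.
\end{equation}
Otherwise there are $\eps_n\to0$ and $v_n$ for which the left side equals one while $(L+\eps_n^2)v_n\to0$ in $\cE^*$. Every weak limit point of $v_n$ in $\cE$ solves $Lv=0$, and so it vanishes. By compactness $|r|^{-2}v_n\to0$ in $\ell^2$, which contradicts \eqref{eq:garding}.

By \eqref{eq:garding}, the negative spectrum of $L$ consists of eigenvalues. So \eqref{eq:apriori} proves the first claim. It also shows that $v_\eps=(L+\eps^2)^{-1}g$ is bounded in $\cE$.

\emph{Step 2: the continuum equation.} Write $h=\hr$ for the Friedrichs extension. For $f\in L^2$, decompose
\[
(h+\eps^2)^{-1}f=\Phi+\sum_{|\nu|<1}c_\nu\,\chi_\eps\varphi_\nu,
\]
with $\Phi$ in the minimal domain. At $\eps=1$, each $c_\nu$ is a bounded non-zero functional of $f$. It is represented by a vector $\kappa_\nu$ in the mode $y_\nu$, and we put $A_\nu=\|\kappa_\nu\|^2$. By scaling,
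\begin{equation}\label{eq:scaling}
c_\nu=\langle\kappa_\nu^\eps,f\rangle,\qquad\|\kappa^\eps_\nu\|^2=A_\nu\eps^{2|\nu|-2},\qquad\|h\Phi\|\le C\|f\|,
\end{equation}
where the vectors $\kappa^\eps_\nu(r)=\eps^{|\nu|}\kappa_\nu(\eps r)$ are mutually orthogonal. Moreover,
\begin{equation}\label{eq:rellich}
\|\nabla^2\Phi\|+\big\||r|^{-1}\nabla\Phi\big\|+\big\||r|^{-2}\Phi\big\|\le C\|h\Phi\| .
\end{equation}
It suffices to check this for test sections on $\bbR^2\setminus\{0\}$. The first term is bounded by integration by parts. Since the holonomy is non-trivial, $\int|u|^2d\theta\le C\int|\nabla_\theta u|^2d\theta$ on every circle. Applying this to the components of $\nabla\Phi$, and then to $\Phi$, bounds the other two terms.

\emph{Step 3: discretization.} Let $j_\ell(z)=\ell^{-2}j(z/\ell)$ be a mollifier supported in $|z|\le\ell$, where $\ell$ is large and independent of $\eps$. Define $S:L^2\to\ell^2$ by $(Sf)(r)=(j_\ell*f)(r)$ for $|r|>2\ell$, and by $(Sf)(r)=0$ otherwise. Constants that may depend on $\ell$ are written $C_\ell$. We claim that, for $v\in\ell^2$,
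\begin{align}
\big|\|S^*v\|-\|v\|\big|&\le C\ell^{-1}\|v\|+C_\ell\|v\|_\cE,\label{eq:S1}\\
\big|\langle v,(LS-Sh)\Phi\rangle\big|&\le\big(C\ell^{-1}\|v\|+C_\ell\|v\|_\cE\big)\|f\|.\label{eq:S2}
\end{align}
For \eqref{eq:S1}, note that $\sum_rj_\ell(r-y)=1+O(\ell^{-1})$. For $|y|>4\ell$, the value $(S^*v)(y)$ is this sum times the value of $v$ at the nearest lattice point, up to $C_\ell$ times nearby differences of $v$. The region $|y|\le4\ell$ is controlled by \eqref{eq:growth}.

For \eqref{eq:S2}, apply Taylor's formula to $j_\ell*\Phi$ at a point with $|r|>4\ell$. The remainder for a jump $z$ is at most
\[
C|t(z)|\,|z|^3\,\ell^{-2}\,\|\nabla^2\Phi\|_{L^2(|y-r|\le\ell+|z|)} .
\]
The last norm, as a function of $r$, has $\ell^2$ norm at most $C(\ell+|z|)\|\nabla^2\Phi\|$. The sum of the remainders thus has norm at most $C\ell^{-1}\|f\|$. By \eqref{eq:rellich}, the section $j_\ell*\Phi$ and its first two derivatives are at most $C_\ell|r|^2\|f\|$. Hence the truncation of the moments, the kernel $U$ and the region $|r|\le4\ell$ contribute at most $C_\ell|r|^{-4}\|f\|$ pointwise. Their $\cE^*$ norm is at most $C_\ell\|f\|$, and \eqref{eq:S2} follows.

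\emph{Step 4: duality.} We test the equation for $v_\eps$ against
\[
\Theta=S\Phi+\sum_{|\nu|<1}c_\nu\,\chi_\eps u_\nu .
\]
With $b_\nu=\langle g,u_\nu\rangle$, the rapid decrease of $g$ gives
\[
\Big|\langle v_\eps,(L+\eps^2)\Theta\rangle-\sum_\nu b_\nu c_\nu\Big|\le C_\ell\|f\| .
\]
Put $\zeta_\nu=(h+\eps^2)(\chi_\eps\varphi_\nu)$. Then
\[
(L+\eps^2)\Theta-Sf=(LS-Sh)\Phi+\sum_\nu c_\nu\big((L+\eps^2)(\chi_\eps u_\nu)-S\zeta_\nu\big).
\]
The section $\zeta_\nu$ is supported in $|r|\le C/\eps$, and $|\nabla^i\zeta_\nu|\le C\eps^2|r|^{|\nu|-i}$ for $i=0,1$. Thus $\|S\zeta_\nu-\zeta_\nu\|_{\ell^2}\le C_\ell\eps$. By \eqref{eq:qmrel} and \eqref{eq:growth}, each bracket in the last sum has norm at most $C_\ell\eps|\log\eps|^{1/2}$. Now use \eqref{eq:scaling}, \eqref{eq:S2} and Step 1, and take the supremum over $\|f\|=1$. We obtain
\[
\Big\|S^*v_\eps-\sum_\nu\bar b_\nu\kappa^\eps_\nu\Big\|\le\big(C\ell^{-1}+C_\ell\,\eps^\beta|\log\eps|^{1/2}\big)\|v_\eps\|+C_\ell .
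\]
Combine this with \eqref{eq:S1} and multiply by $\eps^{1-\beta}$. For large $\ell$ the error terms containing $\|v_\eps\|$ can be absorbed, so $\eps^{1-\beta}\|v_\eps\|$ is bounded. Letting first $\eps\to0$ and then $\ell\to\infty$ gives the stated limit.
\end{proof}

\subsection{Fractional statistics in the two-point function}

\begin{thm}\label{thm:threshold}
Let $H$ be as in Theorem~\ref{thm:LM}. Let $a$ and $b$ be species with dual modules and $\vartheta_a^2\ne1$, and put $p_*=k_a+k_b$ and $E_*=E_a^0+E_b^0$. For every local observable $O$, the limit
\[
c_O=\lim_{\delta\downarrow0}\;\delta^{-1-\beta}\,S_O\big(p_*,[E_*,E_*+\delta]\big)
\]
exists and is finite. It is strictly positive for all $O$ outside a proper linear subspace of the local observables.
\end{thm}

\begin{proof}
Let $\xi_{ab}$ be the component of $\xi$ in $\cH_{ab}$. It is neutral, because observables act by morphisms, and it decreases rapidly in $|x|$. By Proposition~\ref{prop:normal}(iv), no other component contributes to $S_O$ near $E_*$. Put
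\[
g=\sum_{y\in\bbZ^2}T_y\big(\ep{-\iu k\cdot x}\xi_{ab}\big).
\]
This is a rapidly decreasing section that depends only on $r$. By the definition of $L$,
\[
\sum_y\ep{\iu p_*\cdot y}\big\langle\xi_{ab},\ep{\iu tK}T_y\xi_{ab}\big\rangle=\ep{\iu tE_*}\big\langle g,\ep{\iu tL}g\big\rangle .
\]
Hence $S_O(p_*,[E_*,E_*+\delta])=\mu([0,\delta])$ for small $\delta$, where $\mu$ is the spectral measure of $g$ for $L$. Proposition~\ref{prop:resolvent} says that, as $y\downarrow0$,
\[
\int_{[0,\infty)}\frac{d\mu(E)}{(E+y)^2}=(A+o(1))\,y^{\beta-1},\qquad A=\sum_{|\nu|=\beta}A_\nu|\langle g,u_\nu\rangle|^2 .
\]
By Karamata's Tauberian theorem for Stieltjes transforms \cite[Section 1.7]{BGT}, this is equivalent to
\[
\mu([0,\delta])=\frac{A+o(1)}{\Gamma(2+\beta)\Gamma(1-\beta)}\,\delta^{1+\beta}.
\]

It remains to show that the linear functional $O\mapsto\langle u_\nu,g\rangle$ is non-zero for $|\nu|=\beta$. We have $u_\nu\ne0$, since $\varphi_\nu$ violates \eqref{eq:growth} and so does not lie in $\cE$. Choose a configuration $x$ with $u_\nu(r)\ne0$. Choose a local morphism $O'$ that maps $\Omega$ to a non-zero neutral vector in the fibre at $x$. The functional does not vanish on the quasi-local observable $\alpha^{-1}(O')$.

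By Proposition~\ref{prop:normal}(i), there are $O_n\in\cA_{B_n(0)}$ with $\|\alpha(O_n)-O'\|=O(n^{-\infty})$. By the same estimate, the components of $\alpha(O_n)\Omega$ at configurations $x'$ not contained in $B_{2n}(0)$ are $O(|x'|^{-\infty})$, uniformly in $n$. The corresponding sections $g$ thus converge in every polynomially weighted norm. Since $u_\nu$ is polynomially bounded, the functional is non-zero on $O_n$ for large $n$.
\end{proof}

\end{document}
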